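\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathscr E}
\newcommand{\K}{\mathscr K}
\newcommand{\Ck}{\mathscr C}
\newcommand{\Nop}{\mathscr N}
\newcommand{\uu}{\mathbf u}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title[The semiclassical Einstein equation]{The Cauchy problem for the semiclassical Einstein equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local existence and geometric uniqueness for the semiclassical Einstein equation in four dimensions, with no assumption of symmetry, smallness or analyticity. The source is a Klein-Gordon field in a Hadamard state, with any mass, any curvature coupling $\xi\neq1/6$ and any renormalisation constants. The main step is a non-perturbative construction of the retarded Green operator for the linearised equation, on an arbitrary smooth background and in an arbitrary Hadamard state. We also construct exact solutions without Killing fields.
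\end{abstract}
\maketitle

\section{Introduction}
The effective action of a quantum field theory should determine the evolution of the mean field, as the classical action does for the classical field. In Lorentzian signature this is a statement about a Cauchy problem. The corresponding equation is non-local, depends on a state, and contains more derivatives than its classical counterpart.

This problem underlies the Lorentzian functional Renormalization Group, introduced for scalar fields in \cite{DDPR} and extended to gauge theories and gravity by D'Angelo and Rejzner \cite{DR}. That framework requires two inversions. The quantum equation of motion has to be solved for the mean field, and a Green operator has to be found for its linearisation, the \emph{quantum wave operator}. In \cite{DR} both are treated by formal series, and the construction of the interacting propagator is identified as the main obstacle to applications. D'Angelo and Pinamonti \cite{DP} obtained local solutions of the flow in the local potential approximation, where the quantum wave operator is a differential operator.

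In this paper we perform both inversions non-perturbatively, keeping the full non-locality, for gravity coupled to quantum matter. At leading order in the inverse number of matter fields, the causal equation of motion for the mean metric is formally \cite{HH} the \emph{semiclassical Einstein equation}
\begin{equation}\label{eq:SCE}
\E_{ab}(g,\omega):=a_0\,g_{ab}+a_1G_{ab}+a_2I_{ab}+a_3J_{ab}-\langle T_{ab}\rangle_\omega=0 .
\end{equation}
Here $I$ and $J$ are the variations of $\int R^2$ and $\int R_{ab}R^{ab}$, and the $a_i$ are real constants. A constant local regulator for the matter field only shifts its mass.

The equation has had a precise meaning since the work of Wald \cite{Wald}. Existence theorems are known for cosmological spacetimes \cite{Pin,PS,MPS,GS} and in static settings \cite{San,JA}. The linearisation around Minkowski space has been studied in \cite{Hor,FW}. The general initial value problem is the subject of conjectures by Ju\'arez-Aubry, Kay, Miramontes and Sudarsky \cite{JKMS}. To our knowledge, neither existence nor uniqueness has been proved for general data.

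Our main result, Theorem \ref{thm:main}, gives both. \emph{If a smooth metric and a Hadamard state satisfy \eqref{eq:SCE} to infinite order on a Cauchy surface, then a neighbourhood of that surface carries an exact smooth solution with the same data, unique up to diffeomorphism.} The hypothesis is clearly necessary. Theorem \ref{thm:examples} shows that it is met by metrics with no continuous symmetry.

The difficulty is that the quantum wave operator behaves like $\square^2\log(-\square)$. Its characteristics are double, so inverting it gains only two derivatives, while the response of $\langle T_{ab}\rangle$ loses four. We show that the excess either is a gauge term, or acts through a single scalar whose regularity is improved by the conservation law. We then invert the logarithm on a curved background, using the sharp constant in the energy inequality. The Nash-Moser theorem completes the proof.

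Several ingredients are borrowed. The idea of isolating and inverting the logarithmic term is due to Meda, Pinamonti and Siemssen \cite{MPS}, in the homogeneous case. We use Riesz distributions \cite{Riesz}, commutation with vector fields tangent to a cone \cite{MR}, a multiplier for the Bianchi identity in the spirit of DeTurck \cite{DeT}, and reference fields as in \cite{KT}.

The paper is organised as follows. Section \ref{sec:setting} fixes the setting, and Section \ref{sec:state} controls the dependence of the state on the metric. Section \ref{sec:calculus} develops a calculus of retarded operators. Sections \ref{sec:wave} and \ref{sec:green} form the core of the paper: there we decompose and invert the quantum wave operator. Section \ref{sec:nonlinear} treats the non-linear equation.

\section{Semiclassical gravity}\label{sec:setting}

\subsection{States and the stress tensor}
We work in four dimensions, with signature $(-+++)$. The field obeys $P\varphi=0$, where
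\[
P=-\square+m^2+\xi R ,\qquad \xi\neq\tfrac16 .
\]
Let $\sigma(x,x')$ be half the squared geodesic distance. Indices on biscalars denote covariant derivatives, and primed indices refer to $x'$. If $g_a{}^{a'}$ is the parallel propagator, then
\begin{equation}\label{eq:synge}
\sigma^a\sigma_a=2\sigma ,\qquad \sigma^a\sigma_{ac'}=\sigma_{c'} ,\qquad \sigma_a=-g_a{}^{a'}\sigma_{a'} .
\end{equation}
The two-point function of a Hadamard state has the local form
\begin{equation}\label{eq:hadamard}
8\pi^2W=H+w ,\qquad H=\frac U\sigma+V\log\sigma ,\qquad V=\sum_{j\le N}V_j\sigma^j ,
\end{equation}
with the usual $i0$ prescription. The coefficients $U,V_j$ are smooth and solve transport equations along geodesics, with $U(x,x)=1$. The remainder $w$ has any prescribed finite regularity if $N$ is large. In either variable, $PH$ is a smooth function plus a smooth multiple of $\sigma^N\log\sigma$. The Hadamard property is preserved by Cauchy evolution \cite{FSW,Rad}.

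The tensor $\langle T_{ab}\rangle_\omega$ is the coincidence limit of a second-order bidifferential operator applied to $w$, plus a local curvature term. It is conserved \cite{Wald,Mor}. Hence
\begin{equation}\label{eq:bianchi}
\dv_g\E(g,\omega)=0
\end{equation}
for every metric and every Hadamard state. A change of the length scale in the logarithm only changes the constants $a_i$. We write $^\circ$ for the traceless part. On shell, the classical stress tensor is
\begin{equation}\label{eq:T}
T=\big(\nabla\varphi\nabla\varphi+\xi(\Ric-\nabla\nabla)\varphi^2\big)^\circ
+\tfrac14g\,\big((3\xi-\tfrac12)\square-m^2\big)\varphi^2 .
\end{equation}

\begin{definition}
An \emph{initial datum} consists of a smooth globally hyperbolic spacetime $(\mathcal M,g_0)$, a smooth spacelike Cauchy surface $\Sigma$, and a Hadamard state $\omega_0$, such that $\E(g_0,\omega_0)$ vanishes to infinite order on $\Sigma$.

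A \emph{development} is a solution $(g,\omega)$ of \eqref{eq:SCE} on a neighbourhood of $\Sigma$ which has $\Sigma$ as a Cauchy surface. We require that $g$ is smooth and has the same infinite jet as $g_0$ on $\Sigma$, and that $\omega$ is Hadamard and agrees with $\omega_0$ on the algebra of Cauchy data.
\end{definition}

\subsection{The local problem}\label{sec:local}
Near a point of $\Sigma$, choose coordinates with $\Sigma=\{t=0\}$. After a fixed rescaling, which changes only $m$ and the $a_i$, the metric $g_0$ is as close as we wish to the Minkowski metric $\eta$ on a neighbourhood of
\[
\Omega=\{-3<t<1-|\mathbf x|/2\} .
\]
The boundary of $\Omega$ is spacelike. We consider metrics $g$ on $\overline\Omega$ which are close to $g_0$ in $C^d$ and equal to $g_0$ for $t\le-\frac12$. The integer $d$ is fixed, and will be enlarged finitely many times. We extend $g-g_0$ beyond $\Omega$, with support in $t>-1$, by Stein's extension operator and a cutoff. Then $\sigma$ and $H$ are defined on $\Omega\times\Omega$.

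Let $\omega_g$ be the state for $g$ which agrees with $\omega_0$ in the past, and put $\E(g)=\E(g,\omega_g)$. On $\Omega$ this does not depend on the extension. A smooth field on $\overline\Omega$ is called \emph{retarded} if it vanishes for $t\le0$. If $g-g_0$ is retarded, so is $\E(g)-\E(g_0)$.

To deal with \eqref{eq:bianchi} we introduce a multiplier $Y$ and the operator $\Ck Y=(\nabla_{(a}Y_{b)})^\circ$. It satisfies
\begin{equation}\label{eq:divC}
\begin{aligned}
\dv\Ck Y&=\tfrac12\square Y+\tfrac14\nabla\dv Y+\tfrac12\Ric Y ,\\
\dv\dv\Ck Y&=\tfrac34\square\dv Y+\dv(\Ric Y) .
\end{aligned}
\end{equation}
If $\dv\Ck Y=0$, these form a homogeneous normally hyperbolic system for $(Y,\dv Y)$. Therefore a retarded solution of $\dv\Ck Y=0$ vanishes.

The unknown is the pair $(g,Y)$, with $Y$ small in $C^d$. We set
\[
[g]_l=1+\|g\|_{C^{l+d}}+\|Y\|_{C^{l+d}} .
\]
By interpolation, $[g]_i\lesssim[g]_l^{i/l}$ for $i\le l$, and so $[g]_i[g]_j\lesssim[g]_{i+j}$.

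\section{Dependence of the state on the metric}\label{sec:state}
Write $x'=\exp_xz$, where $z$ is expressed in the Gram-Schmidt frame at $x$. In the coordinates $(x,z)$ we have $2\sigma=\eta_{ab}z^az^b$, independently of $g$.

\begin{definition}
A function $b(x,z)$ depending on $(g,Y)$ is \emph{tame} if $\|\partial_x^\alpha b\|_{C^\mu}\le C_\alpha[g]_{|\alpha|}$ for all $\alpha$.
\end{definition}

Here $\mu$ is a large fixed integer, which may decrease by a fixed amount at each of finitely many steps. The exponential map, the parallel propagator, $U$ and $V$ are tame, as one sees by differentiating the ordinary differential equations that define them.

For $w$ more care is needed. We cannot let $N$ grow with $|\alpha|$, because $V_N$ contains $2N+2$ derivatives of $g$. Instead we fix $N\gg\mu$ and use the vector fields
\[
\mathcal Z=\{\partial_{x^a},\ \ \mathcal L_{ab}=z_a\partial_{z^b}-z_b\partial_{z^a}\} ,
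\]
which annihilate $\sigma$.

Let $B=\Omega\cap\{t<-2\}$. Let $\chi(t)$ equal $1$ near $t=-3$ and be supported in $t<-2$, and let $G$ be the retarded Green operator of $P$. The remainder $w$ is recovered from $w^0=w|_{B\times B}$ by applying
\begin{equation}\label{eq:twostep}
w^0\longmapsto\chi w^0-G\big((1-\chi)PH+[P,\chi]w^0\big)
\end{equation}
first in one variable and then in the other. This prescription also makes sense for arbitrary $(g,m^2,w^0)$, with $g$ close to $\eta$. For a Hadamard state all the functions $\mathcal Z^\alpha w^0$ are of class $C^{N-1}$, as follows from \eqref{eq:hadamard} with larger values of $N$.

\begin{lemma}\label{lem:tame}
The function $w$ is tame. The same holds for a family $(g_\epsilon,m_\epsilon^2,w^0_\epsilon)$ depending on finitely many parameters, which are treated as additional components of $x$. The constants depend on bounds for $m^2_\epsilon$ and its derivatives, and on the norms $\|\mathcal Z^\alpha w^0_\epsilon\|_{C^{N-1}}$.
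\end{lemma}

\begin{proof}
If a smooth one-form satisfies $\beta_a(z)z^a=0$, then
\begin{equation}\label{eq:koszul}
\beta_a(z)=z^b\int_0^1\tau\,(\partial_b\beta_a-\partial_a\beta_b)(\tau z)\,d\tau .
\end{equation}
This has two consequences. First, $\mathcal Z$ generates all the vector fields that annihilate $\sigma$. So $\mathcal Z$ and the analogous family based at $x'$ are combinations of each other, with coefficients whose $C^l$ norms are $O([g]_l)$.

Secondly, the Gauss lemma gives $(g^{ab}-\eta^{ab})z_b=0$. Hence, in the variable $z$,
\[
P=-\square_\eta+c^{abc}\partial_{z^a}\mathcal L_{bc}+\text{terms of order at most one} .
\]
The fields $\mathcal Z$ commute with $\square_\eta$. If $Pv=e$, it follows that
\[
P\mathcal Z^\alpha v=\mathcal Z^\alpha e+\sum_{|\beta|\le|\alpha|}(c_{\alpha\beta}\cdot\partial_z+c'_{\alpha\beta})\mathcal Z^\beta v ,
\]
where the coefficients are $O([g]_{|\alpha|-|\beta|})$ in $C^N$. For $|\alpha|\le l$ this is a normally hyperbolic system in $z$, with $x$ as a parameter.

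We apply it to the retarded solution in \eqref{eq:twostep}. Since $\mathcal Z$ annihilates $\sigma^N\log\sigma$, the source satisfies $\|\mathcal Z^\alpha e\|_{C^{N-2}}\lesssim[g]_{|\alpha|}$. Retarded distributional solutions are unique, so the energy estimate applies. Induction on $|\alpha|$ and the Sobolev inequality give the same bound for $\mathcal Z^\alpha v$, with a fixed loss of ordinary derivatives. We then change generators and repeat the argument in the other variable. Parameters are treated exactly like $x$.
\end{proof}

Restriction to $z=0$ gives $\|\E(g)\|_{C^l}\lesssim[g]_l$. The families $g+\epsilon_1u_1+\epsilon_2u_2$ show that $\E$ is twice differentiable. They also give the same bound for the first two derivatives, with $[g]_l$ replaced by $[g]_l+\sum\|u_i\|_{C^{l+d}}$, when the $u_i$ are bounded in $C^d$.

\section{Retarded operators}\label{sec:calculus}

\subsection{Algebraic rules}
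Let $S_\alpha(x,x')$ equal $(-\sigma)^\alpha$ for $x'\in J^-(x)$ and zero elsewhere. It extends meromorphically in $\alpha$ as a distribution in $z$, with a simple pole at $-1$ and double poles at $-2,-3,\dots$ \cite{Riesz}. We call the coefficients of negative powers in its Laurent series \emph{polar}. By analytic continuation, $\sigma S_\alpha=-S_{\alpha+1}$ and, in either variable,
\begin{equation}\label{eq:riesz}
\nabla S_\alpha=-\alpha S_{\alpha-1}\nabla\sigma ,\qquad
\square S_\alpha=-\alpha(2\alpha-2+\square\sigma)S_{\alpha-1} .
\end{equation}

The polar coefficients at $-2$ span $\delta(z)$ and a retarded extension $\lambda$ of a multiple of $\delta'(\sigma)$. We normalise $\lambda$ so that in flat space its Fourier-Laplace transform is $\log((\gamma+ip_0)^2+|\mathbf p|^2)$. We denote by $\Lambda$ the operator with kernel $\lambda$, multiplied by parallel propagators when it acts on tensors. It commutes with traces.

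\begin{definition}
For $n\ge2$, the class $\K_n$ consists of operators whose kernels are finite sums of terms $b\rho$. Here $b$ is tame, and $\rho$ is either a polar coefficient of $S_\alpha$ at $-j$ with $j\le n$, or any Laurent coefficient at $-j$ with $j\le n-1$. We call the integer $j$ the \emph{pole order} of the term.
\end{definition}

Juxtaposition denotes composition, and finite sums are understood. By \eqref{eq:riesz}, composition with $\nabla$ or $\square$ on either side maps $\K_n$ into $\K_{n+1}$.

\begin{lemma}\label{lem:rules}
Let $n\ge2$.
\begin{enumerate}
\item $\nabla\K_n\subset\K_n\nabla+\K_n$.
\item A term of $\K_{n+1}$ whose coefficient vanishes at $z=0$ belongs to $\K_n\nabla+\K_n$.
\item $\K_{n+1}\subset\K_n\square+\K_n\nabla+\K_n$.
\item If $\rho$ is polar of order $n+2$, then $b\,\sigma_{c'}\sigma_{d'}\rho$ acts on traceless symmetric tensors as an element of $\K_n\dv\dv+\K_n\nabla+\K_n$.
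\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use \eqref{eq:synge} to turn an $x$-derivative of $\rho$ into an $x'$-derivative, and integrate by parts. For (2), write $b=b^{a'}\sigma_{a'}$ and use $\sigma_{a'}S_{\alpha-1}=-\alpha^{-1}\nabla_{a'}S_\alpha$.

For (3), note that $\square\sigma=4+O(z^2)$. So $S_{\alpha-1}$ equals $-\square'S_\alpha/(2\alpha(\alpha+1))$, up to a term covered by (2). In (2) and (3) the denominators do not vanish at $\alpha=-n$, so polar terms of top order remain polar.

For (4), use
\[
\sigma_{c'}\sigma_{d'}S_{\alpha-2}
=\frac{\nabla_{c'}\nabla_{d'}S_\alpha}{\alpha(\alpha-1)}+\frac{\sigma_{c'd'}S_{\alpha-1}}{\alpha-1} .
\]
Integrate the first term by parts. The traceless part of the second is covered by (2).
\end{proof}

Each $A\in\K_n$ has a \emph{leading coefficient} $a(x)$, defined as follows: for $z\ne0$, the part of its kernel which is homogeneous of degree $-2n$ in $z$ is $a(x)\square_\eta^{n-2}\lambda$.

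\subsection{Estimates}
Fix $l\ge1$ and $\Theta\ge[g]_l^{1/l}$. For retarded fields put
\[
\|v\|=\sum_{|\alpha|\le l}\Theta^{-|\alpha|}\|e^{-\gamma t}\partial^\alpha v\|_{L^2(\Omega)} ,\qquad
\|v\|_i=\sum_{p\le i}\gamma^{i-p}\|\nabla^pv\| .
\]
We take $\gamma\ge\gamma_l$. The threshold $\gamma_l$ and the implicit constants depend on $l$, but not on $\gamma$, $\Theta$ or $(g,Y)$. This uniformity will give the tame estimates. It holds because $\partial_x^\alpha b=O(\Theta^{|\alpha|})$ for tame $b$ and $|\alpha|\le l$. For instance, the usual energy estimate reads
\begin{equation}\label{eq:energy}
\|v\|_1\lesssim\gamma^{-1}\|\square v\| .
\end{equation}

\begin{lemma}\label{lem:bounded}
A term $b\lambda$ with $b=O(z^q)$, $q\ge1$, has operator norm $O(\gamma^{-q})$. A term of pole order at most one has norm $O(\gamma^{-3/2})$. In particular, if $A\in\K_2$ has leading coefficient $a$, then $\|Av-a\Lambda v\|\lesssim\|v\|$.
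\end{lemma}

\begin{proof}
Fix $t$ and $t'$, with $\tau=t-t'>0$, and rescale space by $\tau$. The kernel is then supported in $|\mathbf x-\mathbf x'|\le2$. It is conormal to a hypersurface which is uniformly close to $|\mathbf x-\mathbf x'|=1$, and whose conormal bundle is a local canonical graph. In three dimensions $\delta'(\sigma)$ defines a Fourier integral operator of order zero, and terms of pole order at most one have negative order.

Such operators are bounded on $L^2$, with a bound depending on finitely many derivatives \cite[Theorem 25.3.1]{Hoer}. Undoing the scaling, we obtain the bounds $C\tau^{q-1}$ and $C\tau(1+|\log\tau|)^C$ respectively. The kernels have degree greater than $-4$, so there is no contribution supported at $\tau=0$. Integration against $e^{-\gamma\tau}d\tau$ proves the weighted $L^2$ estimates.

For derivatives, write the operator as $\langle\rho(z),b(x,z)v(\exp_xz)\rangle$, absorbing the volume density into $b$. By the chain rule, derivatives in $x$ give operators of the same kind, acting on derivatives of $v$.
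\end{proof}

\subsection{The logarithm of the wave operator}

\begin{proposition}\label{prop:log}
The operator $\Lambda$ is a bijection on retarded fields. Its inverse is causal, and $\log\gamma\,\|v\|\lesssim\|\Lambda v\|$.
\end{proposition}

\begin{proof}
We give the proof for scalars. The parallel propagators add a fixed causal operator of norm $O(\gamma^{-1})$, which does not affect the argument.

Let $\tau=t-t'$, let $n=\nabla t$, and let $G_0$ be the retarded Green operator of $-\square$. In flat space, $z_a\lambda$ is $\pm2\partial_a$ of the retarded fundamental solution. In general $\tau=n^a\sigma_a+O(z^2)$. Using the Hadamard form of $G_0$ and Lemma \ref{lem:bounded}, we find that the operator with kernel $\tau\lambda$ is $\pm2nG_0+O(\gamma^{-3/2})$ on $L^2_\gamma=L^2(e^{-2\gamma t}d\mathrm{vol}_g)$.

Let $\mathsf T$ be the classical stress tensor of a massless, minimally coupled field $v$. It satisfies $\mathsf T(n,n)\ge\frac12(nv)^2$. The energy identity with multiplier $e^{-2\gamma t}n$ gives
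\[
(2\gamma-C)\int e^{-2\gamma t}\,\mathsf T(n,n)\le\|\square v\|_{L^2_\gamma}\|nv\|_{L^2_\gamma} .
\]
Thus $nG_0$ has norm at most $(\gamma-C)^{-1}$, and
\begin{equation}\label{eq:sharp}
\|\tau\lambda\|_{L^2_\gamma\to L^2_\gamma}\le2\gamma^{-1}+C\gamma^{-3/2} .
\end{equation}

Let $\Lambda_\Gamma$ have kernel $e^{-\Gamma\tau}\lambda$. We have $\Gamma^{-4}\lambda(z/\Gamma)=\lambda(z)+2\log\Gamma\,\delta(z)$. So, with $c_*=\log|g(n,n)|$,
\[
\Lambda_\Gamma v-(2\log\Gamma+c_*)v\longrightarrow0\qquad(\Gamma\to\infty) ,
\]
uniformly for $v$ in bounded sets of smooth functions. Hence $\Lambda$ is the limit of
\[
A_\Gamma=2\log\Gamma+c_*+(\Lambda-\Lambda_\Gamma) .
\]
The kernel of $\Lambda-\Lambda_\Gamma$ is $\int_0^\Gamma e^{-\Gamma'\tau}\tau\lambda\,d\Gamma'$. By \eqref{eq:sharp} with weight $\gamma+\Gamma'$, its norm on $L^2_\gamma$ is at most $2\log(1+\Gamma/\gamma)+C$. The coefficient of $\log\Gamma$ is the same as in the first term of $A_\Gamma$. For $\Gamma\ge\gamma$ a Neumann series therefore gives a causal inverse, with
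\[
\|A_\Gamma^{-1}\|_{L^2_\gamma\to L^2_\gamma}\le(2\log\gamma-C)^{-1} .
\]

For fixed $\Gamma$ this inverse preserves smoothness, because $\Lambda-\Lambda_\Gamma$ is small in every Sobolev norm when the weight is large. The commutators $\Theta^{-|\alpha|}[\partial^\alpha,A_\Gamma]$ are bounded from $\|\cdot\|$ to $L^2_\gamma$, uniformly in $\Gamma$. Indeed, their coefficients in front of $\lambda$ are of the form $O(z)(1-e^{-\Gamma\tau})$ or $O(z^q)\Gamma^qe^{-\Gamma\tau}$ with $q\ge1$, and the proof of Lemma \ref{lem:bounded} applies to both. For large $\gamma$ we conclude that $\log\gamma\,\|v\|\lesssim\|A_\Gamma v\|$.

Letting $\Gamma\to\infty$ gives the estimate. Finally, for retarded $j$ the family $A_\Gamma^{-1}j$ is bounded in $C^\infty$, and any limit point solves $\Lambda v=j$.
\end{proof}

\begin{lemma}\label{lem:estimates}
We have
\begin{equation}\label{eq:logenergy}
\|\Lambda v\|_1\simeq\|\Lambda\nabla v\|+\gamma\|\Lambda v\|\lesssim\gamma^{-1}\|\Lambda\square v\| .
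\end{equation}
If $A_3\in\K_3$, and if $A_4\in\K_4$ has leading coefficient $a$, then
\begin{equation}\label{eq:K34}
\|A_3v\|_1\lesssim\frac{\|\Lambda\square^2v\|}{\gamma} ,\qquad
\|A_4v-a\Lambda\square^2v\|\lesssim\frac{\|\Lambda\square^2v\|}{\log\gamma} .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bounded} and Proposition \ref{prop:log}, $\|Av\|\lesssim\|\Lambda v\|$ for $A\in\K_2$. There is an extra factor $1/\log\gamma$ if the leading coefficient vanishes.

Rule (1) gives $[\nabla,\Lambda]\in A\nabla+\K_2$, where $A\in\K_2$ has zero leading coefficient. This proves the equivalence in \eqref{eq:logenergy}. For the inequality, apply \eqref{eq:energy} to $\Lambda v$, use rule (3) on $\square\Lambda\in\K_3$, and absorb the terms of lower order.

The commutator $[\nabla,\square]$ has order one. Iterating \eqref{eq:logenergy} therefore gives
\[
\|\Lambda\nabla^p\square^iv\|\lesssim\gamma^{p+2i-4}\|\Lambda\square^2v\|\qquad(p+i\le2) .
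\]
By rule (3), an element of $\K_n$ is a sum of terms $\K_2\nabla^p\square^i$ with $p+i\le n-2$. Together with rule (1), this proves \eqref{eq:K34}.
\end{proof}

\section{The quantum wave operator}\label{sec:wave}
Let $L$ be the derivative of $\E(g)+\Ck_gY$ with respect to $g$. The multiplier contributes only a first-order differential operator. For a variation $u$ of the metric we write
\[
u=h+fg ,\quad\tr h=0 ,\quad s=\dv\dv h ,\quad v=\square f ,\quad\uu=(s,v,\nabla u,u) .
\]
The notation $\K_n\uu$ stands for a sum of operators in $\K_n$ acting on the entries of $\uu$.

\subsection{The kernel away from the diagonal}
The variation of the two-point function is $-(G\,\delta P\otimes1+1\otimes G\,\delta P)W$. Near a point $x$ outside the support of $u$ the parametrix does not change. Expressing $G$ through the commutator function, we obtain the linear response formula: $Lu(x)$ is a non-zero constant times
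\[
\int_{J^-(x)}\mathrm{Im}\,\langle T(x)\,T^{c'd'}(x')\rangle\,u_{c'd'}(x') .
\]
Only the Wick contractions between $x$ and $x'$ contribute. Set
\[
\psi=-\xi s+\xi R^{ab}h_{ab}+(3\xi-\tfrac12)v-m^2f .
\]
Let $K_{22}$, $K_{20}$, $K_{02}$, $K_{00}$ be the imaginary parts, on $J^-(x)\setminus\{x\}$, of
\[
\mathsf W_{ac'}\mathsf W_{bd'} ,\qquad\mathsf W_a\mathsf W_b ,\qquad\mathsf W_{c'}\mathsf W_{d'} ,\qquad\mathsf W^2 ,\qquad\text{where }\mathsf W=H+w .
\]
Symmetrisation in $ab$ and in $c'd'$ is understood from now on. Put $\Phi=K_{02}h+K_{00}\psi$. By \eqref{eq:T}, away from the diagonal,
\begin{equation}\label{eq:response}
\begin{aligned}
\kappa^{-1}Lu={}&\big(K_{22}h+K_{20}\psi+\xi(\Ric-\nabla\nabla)\Phi\big)^\circ\\
&+\tfrac14g\,\big((3\xi-\tfrac12)\square-m^2\big)\Phi ,
\end{aligned}
\end{equation}
with a constant $\kappa\ne0$.

These kernels fit into our calculus, because $\mathrm{Im}\,\sigma^\alpha=\pm\sin(\pi\alpha)S_\alpha$ on the past cone. A power $\sigma^{-n}$ gives a polar coefficient of order $n$. A power multiplied by logarithms gives further Laurent coefficients of the same order. This also extends each term across the diagonal.

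The real part of $w$ enters as a tame coefficient. Its imaginary part vanishes at spacelike separation, and hence to high order on the cone. The terms containing it are therefore tame multiples of $S_0$.

\subsection{Removal of the gauge terms}
Modulo terms of pole order at most one,
\[
\mathsf W_{ac'}=2U\sigma_a\sigma_{c'}\sigma^{-3}
-\big(U\sigma_{ac'}+U_a\sigma_{c'}+U_{c'}\sigma_a+V\sigma_a\sigma_{c'}\big)\sigma^{-2} .
\]
Thus $K_{22}$ has pole order six, whereas \eqref{eq:K34} allows only four. Define the kernels
\begin{align*}
(Z_2)_{b\,c'd'}&=-\tfrac45U^2\sigma_b\sigma_{c'}\sigma_{d'}\,\sigma^{-5}
+\big(\tfrac35U^2\sigma_{bd'}+UU_{d'}\sigma_b\big)\sigma_{c'}\,\sigma^{-4} ,\\
(Z_0)_b&=-\tfrac13U^2\sigma_b\,\sigma^{-3} .
\end{align*}
Differentiation gives, away from the diagonal,
\begin{equation}\label{eq:reduction}
K_{22}-\nabla Z_2=b_{ab}\,\sigma_{c'}\sigma_{d'}\,\sigma^{-5}
+\big(\tfrac25U^2\sigma_{ac'}\sigma_{bd'}+O(z)\big)\sigma^{-4}+\dots ,
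\end{equation}
with $b_{ab}=\frac45g_{ab}+O(z)$. In this computation the terms of order six cancel. The coefficient of $U^2\sigma_a\sigma_{c'}\sigma_{bd'}\sigma^{-5}$ is $-4+\frac85+\frac{12}5=0$, and that of $UU_{d'}\sigma_a\sigma_b\sigma_{c'}\sigma^{-5}$ is $-4+4=0$. The omitted terms lie in $\K_3$, apart from a logarithmic term of order three, which carries the factor $\sigma_a\sigma_{c'}$.

We now apply Lemma \ref{lem:rules}.
\begin{enumerate}
\item[(i)] By rules (2)--(4), the traceless part of \eqref{eq:reduction} acts on $h$ as a non-zero multiple of $\Lambda\square^2h$, plus a multiple of $\square^2h$, plus $\K_3\uu$. The leading coefficient on $s$ vanishes, since $b_{ab}^\circ=O(z)$.
\item[(ii)] $Z_2h\in\K_3\uu$, by rules (2) and (4). By \eqref{eq:synge}, the divergence of $Z_2$ consists of terms of order five containing $\sigma_{c'}\sigma_{d'}$, and polar terms of order at most four. The coefficients of order four are multiples of $g_{c'd'}$ at $z=0$. So also $\dv Z_2h\in\K_3\uu$.
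\item[(iii)] The kernels $Z_0$, $\dv Z_0$ and $K_{20}-\nabla Z_0$ lie in $\K_3$. The leading coefficient of the last is a multiple of $g_{ab}$.
\item[(iv)] $K_{00}\in\K_2$ has non-zero constant leading coefficient. Modulo $\K_2$, the kernel $K_{02}$ is $U^2\sigma_{c'}\sigma_{d'}\sigma^{-4}$ plus terms of $\K_3$ containing $\sigma_{c'}$. Hence $\Phi\in\K_2\uu$, and $\nabla\Phi,\square\Phi\in\K_3\uu$.
\end{enumerate}

Separate from the right-hand side of \eqref{eq:response} the gauge term
\[
\Ck\big(Z_2h+Z_0\psi-\xi\nabla\Phi\big) .
\]
Extend the kernels in (i)--(iv) term by term, and multiply by $\kappa$. We obtain an operator $\Nop$ whose kernel agrees with that of $L$ away from the diagonal.

\subsection{Local terms}
A general third-order term would spoil the estimates. The next lemma excludes such terms.

\begin{lemma}\label{lem:local}
$L-\Nop=D_4+D_2$. Here $D_4u$ is a constant linear combination of metric contractions of $\nabla^4u$, possibly multiplied by $g_{ab}$. The operator $D_2$ is differential, of order at most two, with tame coefficients.
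\end{lemma}

\begin{proof}
The operator $D=L-\Nop$ preserves supports and is continuous from $C^d$ to $C^0$, so it is a differential operator. Its coefficients are found by applying it to monomials cut off in $t<0$. They are tame by Lemma \ref{lem:tame}.

Take normal coordinates at a point $p$ and magnify them by $1/r$. Normalise the rescaled operators so that $\partial^4$ is unchanged. The rescaled metric, mass term and remainder $w$ differ from $(\eta,0,0)$ by $O(r^2|\log r|)$, in all the seminorms of Lemma \ref{lem:tame}. We join the two triples linearly, in the coordinates $(x,z)$, and apply that lemma with a second parameter for the variation $u$. The change of length scale adds $\log r$ times local curvature terms. Thus, on each test tensor,
\[
L_r=L^{(0)}+\log r\,L^{(1)}+O(r^{3/2}) .
\]
The operators $L^{(i)}$ are Poincar\'e invariant, and independent of $p$ and $g$.

The operator $\Nop$ has an expansion of the same form. Indeed, the rescaled $\sigma$ and $U$ equal their flat values up to $O(r^2)$. Each occurrence of $V$, $w$, $m^2$ or $\Ric$ gives a factor $r^2$, up to logarithms.

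A term of order $n$ in $D$ scales as $r^{4-n}$. Hence $D$ has order at most four, and its principal symbol is a fixed invariant one. Let $D_4$ be a covariant operator with this symbol. After rescaling, $D_4$ has constant coefficients up to $O(r^2)$. The expansion has no term of order $r$, so the third-order part of $D-D_4$ vanishes at $p$.
\end{proof}

\begin{proposition}\label{prop:structure}
There is a decomposition $L=M+\Ck Z$, with $Zu\in\K_3\uu$, such that
\begin{equation}\label{eq:structure}
\begin{gathered}
(Mu)^\circ\in(c\Lambda+c')\square^2h+\K_3\uu ,\\
\dv\dv(Mu)^\circ\in\K_4\uu ,\qquad\square\tr Mu\in\K_4\uu .
\end{gathered}
\end{equation}
The leading coefficients of the last two operators on $(s,v)$ are $(c,0)$ and $(c_1,c_0)$. These are constants, with $c\ne0$ and $c_0\ne0$.
\end{proposition}

\begin{proof}
Modulo second-order operators, $D_4u$ is a combination of
\[
\square^2h ,\quad\Ck\square\dv h ,\quad\Ck\nabla s ,\quad\Ck\nabla v ,\quad g\,\square s ,\quad g\,\square v .
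\]
Let $\Ck Z$ collect the gauge terms of $\Nop$ and $D_4$, and put $M=L-\Ck Z$. Second-order differential operators belong to $\K_3\uu$. So (i)--(iv) give the first line of \eqref{eq:structure}, with zero leading coefficients on $s$ and $v$. They also give
\[
Zu ,\ \ \dv Zu ,\ \ \tr Mu\ \in\K_3\uu .
\]
The constant $c_0$ is a non-zero multiple of $(3\xi-\frac12)^2$.

Applying $\dv\dv$ directly to the first line would only give $\K_5\uu$. We use the conservation law instead. Differentiating \eqref{eq:bianchi} shows that $\dv L$ is a differential operator of order at most two. By \eqref{eq:divC},
\[
\dv\dv(Mu)^\circ=\dv\dv Lu-\tfrac34\square\dv Zu-\dv(\Ric Zu)-\tfrac14\square\tr Mu .
\]
Every term on the right lies in $\K_4\uu$. The leading coefficients on $(s,v)$ are determined by the most singular homogeneous part of the kernel at the diagonal. By the first line of \eqref{eq:structure}, this part is that of $c\Lambda\square^2s$.
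\end{proof}

\section{The retarded Green operator}\label{sec:green}

\begin{theorem}[Inversion of the quantum wave operator]\label{thm:green}
For every retarded symmetric tensor $j$ there is a unique retarded $u$ with $Mu=j$. The map $j\mapsto u$ is causal. With $Y'=-Zu$ we have $Lu+\Ck Y'=j$, and
\begin{equation}\label{eq:tameinverse}
\|u\|_{H^l}+\|Y'\|_{H^l}\le C_l\big(\|j\|_{H^{l+d}}+[g]_l\|j\|_{H^d}\big) .
\end{equation}
If $Y=0$, $\E(g)=0$ for $t\ge0$, and $\dv j=0$, then $Lu=j$.
\end{theorem}

\begin{proof}
Define the norms
\begin{align*}
\mathcal X(u)&=\|\Lambda\square^2h\|_1+\gamma^{-1/2}\big(\|\Lambda\square^2s\|+\|\Lambda\square^2v\|\big) ,\\
\mathcal Y(j)&=\|j^\circ\|_1+\gamma^{-1/2}\big(\|\dv\dv j^\circ\|+\|\square\tr j\|\big) .
\end{align*}
By \eqref{eq:logenergy}, $\|\Lambda\square^2\nabla u\|+\|\Lambda\square^2u\|\lesssim\mathcal X(u)$.

The weight $\gamma^{-1/2}$ makes the couplings small in both directions. By \eqref{eq:K34}, a term in $\K_3\uu$ has $\|\cdot\|_1$-norm $O(\gamma^{-1/2})\mathcal X(u)$. A term in $\K_4(\nabla u,u)$ contributes $O(\gamma^{-1/2})\mathcal X(u)$ to the last two entries of $\mathcal Y$. Hence, up to an error $O(1/\log\gamma)\mathcal X(u)$, the three entries of $\mathcal Y(Mu)$ may be replaced by
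\begin{equation}\label{eq:triangular}
c\Lambda\square^2h ,\qquad c\Lambda\square^2s ,\qquad\Lambda\square^2(c_1s+c_0v) .
\end{equation}
Since $c\,c_0\ne0$, we obtain $\mathcal Y(Mu)\simeq\mathcal X(u)$ for large $\gamma$. This proves uniqueness.

For existence, consider
\[
M_0u=c\Lambda\square^2h+\tfrac14g\,\Lambda\square(c_1s+c_0v) .
\]
By Proposition \ref{prop:log}, $M_0$ has a causal inverse on retarded tensors: one solves first for $h$ and then for $f$.

The operator $M_0$ also satisfies \eqref{eq:structure}, with the same leading coefficients. Indeed, \eqref{eq:synge} gives $\dv\Lambda-\Lambda\dv\in\K_2$. Moreover, $[\dv\dv,\square^2]$ is a second-order operator composed with $\square$, plus a third-order operator. So \eqref{eq:triangular} applies to $M_0$ as well, and for large $\gamma$
\[
\mathcal Y\big((M-M_0)u\big)\le\tfrac12\,\mathcal Y(M_0u) .
\]
The series $u=M_0^{-1}\sum_{n\ge0}(1-MM_0^{-1})^nj$ does not depend on $l$ or $\gamma$. It converges for every $l$, so it defines a smooth solution, which depends causally on $j$.

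Now take $\gamma=\gamma_l$ and $\Theta=[g]_l^{1/l}$. Multiply $\mathcal X(u)\lesssim\mathcal Y(j)$ by $\Theta^l$ and interpolate. This gives \eqref{eq:tameinverse} for $u$. The bound for $Zu$ follows from the chain rule, because its kernel has finite order in $z$ and tame coefficients.

Under the last hypotheses $\dv L=0$. Then $\dv\Ck Y'=0$, and so $Y'=0$.
\end{proof}

The proof also gives
\begin{equation}\label{eq:gain}
\gamma^5\|u\|\lesssim\gamma^2\|u\|_3\lesssim\mathcal X(u)\lesssim\mathcal Y(j) .
\end{equation}

\begin{remark}\label{rem:extra}
By \eqref{eq:gain}, the theorem still holds if $M$, $Z$ and $\dv Z$ contain additional causal terms $Q$ with $\|Qu\|_2\lesssim\|u\|_3$. Such terms contribute $O(\gamma^{-2})\mathcal X(u)$ to $\mathcal Y(Mu)$.
\end{remark}

\begin{remark}\label{rem:adjoint}
Suppose that $Y=0$ and that $\E(g)=0$ for $t\ge0$. Then the theorem holds on $\Omega\cap\{t\ge0\}$ for the transpose $L^T$, with time reversed and with sources vanishing near the upper boundary. Indeed, the commutator is antisymmetric, so $L^T$ has the form \eqref{eq:response} on the future cone. The expansion in Lemma \ref{lem:local} can be transposed. Finally, $L$ annihilates Lie derivatives of $g$ along retarded vector fields, so $\dv L^T=0$.
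\end{remark}

\section{Solution of the semiclassical Einstein equation}\label{sec:nonlinear}
We use the Nash-Moser theorem in the form given by Saint Raymond \cite{SR}. Let $F$ be a twice differentiable map between the smooth vectors of two Banach scales, the first of which has smoothing operators. Suppose that, for $|y|_{3d}<\delta$ and $l\ge d$,
\begin{gather*}
|F(y)|_l\le C_l(1+|y|_{l+d}) ,\\
|F'(y)y_1|_{2d}\le C|y_1|_{3d} ,\qquad|F''(y)(y_1,y_2)|_{2d}\le C|y_1|_{3d}|y_2|_{3d} ,
\end{gather*}
and that $F'(y)$ has a right inverse $R(y)$ with
\[
|R(y)j|_l\le C_l\big(|j|_{l+d}+|y|_{l+d}|j|_{2d}\big) .
\]
If $|F(0)|_{2d}$ is small enough, in terms of $\delta$ and finitely many of the constants, then $F$ has a smooth zero with $|y|_{3d}\le\delta$.

We apply this to retarded fields on $\Omega$, with Sobolev norms. For smoothing, we convolve with dilates of a Schwartz function of integral one, with vanishing higher moments and with support in a narrow forward cone. This uses only values in $\Omega$, and it preserves retarded fields.

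\subsection{Existence and uniqueness}

\begin{theorem}[The Cauchy problem]\label{thm:main}
Let $\xi\ne1/6$, and let $m$ and $a_0,\dots,a_3$ be arbitrary. Every initial datum has a development. Any two developments are related near $\Sigma$ by a diffeomorphism which agrees with the identity to infinite order on $\Sigma$.
\end{theorem}

\begin{proof}
We first keep $g_0$ in the past of $\Sigma$ and solve towards the future.

\emph{Local existence.} In the setting of Section \ref{sec:local}, let $\chi_0\in C_c^\infty(\mathbb R)$ equal $1$ on $[-1,1]$. Define
\[
j_\epsilon=\chi_0(t/\epsilon)\,\mathbf 1_{t>0}\,\E(g_0) .
\]
By hypothesis, $j_\epsilon$ is smooth and tends to zero in $C^\infty$ as $\epsilon\to0$. For retarded $y=(g-g_0,Y)$, put
\[
F(y)=\E(g)+\Ck_gY-\E(g_0)+j_\epsilon .
\]
Lemma \ref{lem:tame} and Theorem \ref{thm:green} give the Nash-Moser hypotheses, uniformly in $\epsilon$. So $F$ has a zero when $\epsilon$ is small.

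For $0\le t<\epsilon$ this zero satisfies $\E(g)+\Ck Y=0$. By \eqref{eq:bianchi}, $\dv\Ck Y=0$ there. Hence $Y=0$ and $\E(g)=0$ for $0\le t<\epsilon$.

\emph{Local uniqueness.} Let $g$ and $\tilde g$ be two such solutions, not necessarily obtained in this way. Solve the wave map equation from $\tilde g$ to $g$, with the map equal to the identity in the past, and transport $\tilde g$ by this map. We may shrink $\Omega$. Then $u=\tilde g-g$ is retarded, and
\[
\mathcal Gu:=\dv u-\tfrac12\nabla\tr u
\]
is quadratic in $u$.

Write $|\cdot|_i$ for the norm of $H^i(\Omega_\epsilon)$, where $\Omega_\epsilon=\Omega\cap\{t<\epsilon\}$. These domains are uniformly Lipschitz, so extension and interpolation estimates hold uniformly in $\epsilon$ \cite{Ry}. Since $u$ is retarded, $|u|_i\to0$ as $\epsilon\to0$, for every $i$. Taylor's formula and causality give
\[
|Lu|_0+|\mathcal Gu|_0\lesssim|u|_{3d}^2 .
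\]

Let $j$ be a test tensor in $\Omega_\epsilon$. The operator $\dv\mathcal G^T$ is a multiple of $\square+\Ric$. So there is an advanced solution $Y_1$ of $\dv(j-\mathcal G^TY_1)=0$. By Remark \ref{rem:adjoint}, there is an advanced solution of $L^Tu_1=j-\mathcal G^TY_1$ in $t\ge0$. Both are supported in $\Omega_\epsilon$, and their $L^2$ norms are $O(|j|_{3d})$. Thus
\[
|\langle j,u\rangle|=|\langle u_1,Lu\rangle+\langle Y_1,\mathcal Gu\rangle|\lesssim|j|_{3d}\,|u|_{3d}^2 .
\]
By duality and interpolation,
\[
|u|_{-3d}\lesssim|u|_{3d}^2\lesssim|u|_{-3d}\,|u|_{9d} .
\]
For small $\epsilon$ this forces $u=0$ on $\Omega_\epsilon$.

\emph{Gluing.} Put each local solution in wave map gauge relative to $g_0$, by a map equal to the identity in the past. By local uniqueness, and by uniqueness for wave maps, the resulting germs along $\Sigma$ agree on overlaps. Since $\Sigma$ is closed in a paracompact manifold, they define a metric $g$ on a neighbourhood of $\Sigma$. We shrink this neighbourhood so that $\Sigma$ is a Cauchy surface.

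The state $\omega_g$ is obtained from $\omega_0$ by the isomorphism of field algebras given by Cauchy evolution. It is therefore positive, and it is Hadamard. Now $(g,\omega_g)$ is again an initial datum. The same construction with time reversed leaves its future unchanged and solves the equation in the past. This gives a development.

Finally, either half of a development can be joined smoothly to the opposite half of $g_0$. So the uniqueness argument applies to both halves of any two developments. Their states correspond, because they agree on Cauchy data.
\end{proof}

\subsection{Solutions without symmetry}
An initial datum satisfies infinitely many compatibility conditions. We now show that these do not force any symmetry.

\begin{theorem}\label{thm:examples}
Let $\xi\ne1/6$, and choose $a_0$ so that the Minkowski vacuum solves \eqref{eq:SCE}. Then \eqref{eq:SCE} has smooth globally hyperbolic solutions, with Hadamard states, whose metrics have no non-zero local Killing field.
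\end{theorem}

\begin{proof}
Take $g_0=\eta$, with the vacuum state. After shrinking $\Omega$, choose four real solutions $\Psi_0^A$ of $P\Psi=0$ whose differentials are independent on $\overline\Omega$. Write $T_g[\Psi]$ for the sum of the four classical stress tensors.

Fix $p\in\Omega$ with $t(p)>0$. Call an endomorphism field \emph{generic} if, at $p$, it has four distinct real eigenvalues with independent differentials. This is an open condition on its first jet. The first jet of a linearised Ricci tensor is constrained only by the contracted Bianchi identity, which can be met by adjusting off-diagonal entries. So there is a retarded $q$ whose linearised Ricci tensor is generic.

\emph{The linear equation.} The tensor $T_\eta[\Psi_0]-Lq$ is conserved. By the Poincar\'e lemma, near $p$ it equals $\partial_c\partial_dA^{acbd}$, where $A=O(|x-p|^2)$ has the Riemann symmetries. Cut off $A$ at distance $r$ from $p$. The resulting conserved tensor $j_r$ has derivatives $O(r^{-|\alpha|})$.

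Solve $Lu_r=j_r$ by Theorem \ref{thm:green}. We use \eqref{eq:gain} with $\gamma=\Theta=1/r$, and the Sobolev inequality at scale $r$, to find
\[
\partial^\alpha u_r(p)=O(r^{7/2-|\alpha|}) .
\]
Fix $r$ so small that $u_0=q+u_r$ still has generic linearised Ricci tensor. The tensor $j=Lu_0-T_\eta[\Psi_0]$ is conserved, and it vanishes near $p$.

\emph{The non-linear equation.} For $g$ near $\eta$, let $\Psi(g)$ solve
\begin{equation}\label{eq:Psi}
\sum_A(P_g\Psi^A)\,\partial_b\Psi^A=(\dv_gj)_b ,\qquad\Psi=\Psi_0\ \text{ for }t\le0 .
\end{equation}
The differentials are independent, so this is a semilinear wave system. It has the solution $\Psi_0$ for $g=\eta$. By the standard energy estimates it has a solution for nearby $g$, with tame bounds. Since $\dv T_g[\Psi]=-\sum(P\Psi^A)\,d\Psi^A$, the tensor
\[
\E_\epsilon(g)=\E(g)-\epsilon\,T_g[\Psi(g)]-\epsilon j
\]
is conserved for all such $g$. It is retarded if $g-\eta$ is.

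The variation of \eqref{eq:Psi} is a wave equation for $\delta\Psi$. Its source consists of first-order terms in $u$ and the term $\xi\Psi\,\delta R$, where $\delta R=s-3v+O(u)$. By \eqref{eq:energy},
\[
\|\delta\Psi\|_3\lesssim\gamma^{-1}\big(\|u\|_3+\|s\|_2+\|v\|_2\big)\lesssim\gamma^{-2}\mathcal X(u) .
\]
In the variation of $T_g[\Psi]$, the term $(\nabla\nabla(\Psi\,\delta\Psi))^\circ$ is a gauge term, and we include it in $Z$. Elsewhere, including in $\dv Z$, we eliminate $\square\delta\Psi$ by the wave equation. What remains are second-order differential operators in $u$, and first-order ones in $\delta\Psi$. The former belong to $\K_3\uu$. The latter have $\|\cdot\|_2$-norm $O(\gamma^{-2})\mathcal X(u)$, which is the bound used in Remark \ref{rem:extra}. So Theorem \ref{thm:green} applies to $\E_\epsilon$, uniformly for small $\epsilon$.

By construction, $\E_\epsilon(\eta+\epsilon u_0)=O(\epsilon^2)$ in $C^\infty$. Apply the Nash-Moser theorem to
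\[
F(y)=\epsilon^{-3/2}\big(\E_\epsilon(g)+\Ck_gY\big) ,\qquad(g,Y)=(\eta+\epsilon u_0,0)+\epsilon^{3/2}y .
\]
The constants are uniform in $\epsilon$, and $F(0)=O(\epsilon^{1/2})$. We obtain a zero, and conservation again gives $Y=0$.

Restrict to a small causally convex neighbourhood of $p$ on which $j=0$. There $P_g\Psi^A=0$. Hence $W_g+\epsilon\sum_A\Psi^A\otimes\Psi^A$ is the two-point function of a quasifree Hadamard state, and $\E_\epsilon(g)=0$ is equation \eqref{eq:SCE} for this state.

Finally, $g=\eta+\epsilon u_0+O(\epsilon^{3/2})$ in $C^3$, so $\Ric(g)$ is generic for small $\epsilon>0$. After shrinking the neighbourhood, its eigenvalues are coordinates. A Killing field annihilates them, and therefore vanishes.
\end{proof}

\section{Conclusions and Outlook}
We have shown that the semiclassical Einstein equation determines the metric and the state locally, from any data that satisfy the necessary compatibility conditions. For this equation, Theorem \ref{thm:green} constructs the retarded Green operator of the quantum wave operator, without a derivative expansion and without formal power series. The logarithmic term dominates at high frequency, and this is why the renormalisation constants need no sign or size restrictions.

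The results are local in time. We give no lower bound on the time of existence in terms of macroscopic scales, and we do not exclude the runaway solutions discussed in \cite{Hor,FW}. We have not treated conformal coupling, for which the constant $c_0$ vanishes.

Fluctuations of the metric itself are also not included, so we have not solved the full flow equation of \cite{DR}. Their first contribution to the flow requires a Feynman inverse of $L$. A natural next step is to construct it from the retarded and advanced inverses obtained here, together with a choice of state for the metric fluctuations.

\end{document}
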